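\documentclass{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Av}{Av}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title[Exact vertex operators for the AKNS hierarchy]{Exact vertex operators for the AKNS hierarchy: A product representation of its flows and the sharp regularity threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{AKNS hierarchy, vertex operators, B\"acklund transformations, commuting flows, well-posedness}

\begin{abstract}
The vertex operator representation of the periodic AKNS hierarchy, known as an identity between formal series, is shown to hold exactly at finite values of the spectral parameter and for rough matrix potentials. In the focusing and defocusing reductions, explicit products of vertex operators converge to the $n$-th flow in $H^s$ for all $s\ge (n-2)/2$. Consequently every equation of the hierarchy is globally well-posed in this range. The exponent is shown to be optimal.
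\end{abstract}
\maketitle

\section{Introduction}

Much of the algebraic structure of the AKNS hierarchy \cite{AKNS} is encoded in one shift of all its time variables, called a vertex operator or Miwa shift \cite{DJM,Ne,PV,DMH}. Blackmore and Prykarpatsky \cite{BP} identified this shift, for periodic potentials, with the solutions of a pair of Riccati equations, and recovered from it the vector fields of the hierarchy. Their identity relates asymptotic series. It requires smooth potentials and gives no information on the existence of the flows. Here we make it exact, and then use it to integrate the hierarchy in every Sobolev space in which the flows are continuous.

We first fix the setting. Consider the $2\pi$-periodic spectral problem
\begin{equation}\label{spec}
f_x=\ell(z)f,\qquad \ell(z)=zE+Q,\qquad
E=\begin{pmatrix}1&0\\0&0\end{pmatrix},\quad
Q=\begin{pmatrix}0&u\\v&0\end{pmatrix},
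\end{equation}
where $u$ and $v$ are complex matrices of sizes $p\times q$ and $q\times p$. For $p=q=1$ this is the problem of \cite{BP}, up to a scalar shift of $\ell$. We write $Q=(u,v)$, denote blocks by superscripts, and use the Frobenius norm on matrices. The symbol $\int$ without limits is the mean over a period, $\partial=d/dx$, $\jb k=1+|k|$, and
\[
\|f\|_s^2=\sum_k\jb k^{2s}|\hat f_k|^2,\qquad \|f\|=\|f\|_0,\qquad |f|_W=\sum_k|\hat f_k|.
\]
Let $M^s$ be the space of potentials with $u,v\in H^s$. Given $\delta\in(0,1)$ and a bound $\rho$ for $\|Q\|$, we call $z$ \emph{large} if $|\operatorname{Re}z|\ge\delta|z|$ and $\kappa:=|z|$ exceeds a constant depending only on $\delta$ and $\rho$.

For large $z$ the Riccati equations
\begin{equation}\label{ric}
(z-\partial)a=u-ava,\qquad (z+\partial)b=v-bub
\end{equation}
have unique small periodic solutions $a(z)$, $b(z)$ (Lemma \ref{series}). They define a projector
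\begin{equation}\label{proj}
P(z)=\binom1b(1+ab)^{-1}\begin{pmatrix}1&a\end{pmatrix},\qquad P_x=[\ell(z),P].
\end{equation}
Its formal expansion $P\sim\sum_{j\ge0}P_jz^{-j}$ has differential polynomials as coefficients, and the vector fields of the hierarchy are $K_j=[E,P_{j+1}]$. Thus
\[
K_0=(u,-v),\qquad K_1=(u_x,v_x),\qquad K_2=(u_{xx}-2uvu,\,-v_{xx}+2vuv).
\]
We introduce the generating vector fields
\begin{equation}\label{gen}
Y_z=[E,P(z)],\qquad Z_z=Y_z-z^{-1}K_0,\qquad
D_z=\int_1^\infty zZ_{rz}\,dr\sim\sum_{j\ge1}\frac{K_j}{jz^j}.
\end{equation}
The main result of \cite{BP} states that $za=e^{D_z}u$ and $zb=e^{-D_z}v$ as formal series. The vertex operators $X_z^\pm=e^{\pm D_z}$ are characterized there by the relation $\partial_zX^\pm_z=\mp Z_z\circ X_z^\pm$. The exact version is as follows.

\begin{theorem}\label{A}
Let $\|Q\|\le\rho$ and let $z,w$ be large.

\textup{(a)} If $\|v\|_1\le\rho$, then
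\[
X_z^+Q:=\big(za,\ v+z^{-1}(v_x+vav)\big)
\]
satisfies $\partial_zX_z^+Q=-Z_z(X^+_zQ)$ in $M^0$, and $X^+_zQ\to Q$ as $z\to\infty$. If $\|u\|_1\le\rho$, the same holds with the opposite sign for $X_z^-Q:=(u-z^{-1}(u_x-ubu),\,zb)$.

\textup{(b)} If $\delta\le|z/w|\le\delta^{-1}$, then $D_{z,w}:=D_z-D_w$ is an analytic vector field near $Q$ in $M^0$. Its flow from $Q$ exists up to time one, and its time-one map is
\begin{equation}\label{two}
X_{z,w}Q=\Big(\frac zw\big[u+(w-z)(1+ab)^{-1}a\big],\
\frac wz\big[v-(w-z)b(1+ab)^{-1}\big]\Big),
\end{equation}
where $a=a(z)$ and $b=b(w)$.
\end{theorem}

Now fix $\sigma=\pm1$ and let $M^s_\sigma\subset M^s$ be the real subspace $v=\sigma u^*$. On it the $n$-th equation of the hierarchy is
\begin{equation}\label{eq}
dQ/dt=\epsilon_nK_n(Q),\qquad \epsilon_n=i^{\,n-1}.
\end{equation}
For $n=2$ this is the matrix nonlinear Schr\"odinger (NLS) equation, defocusing for $\sigma=1$ and focusing for $\sigma=-1$. For $n=3$ it is the complex matrix modified KdV equation. For small real $h\ne0$ we form the product of $n$ vertex operators
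\begin{equation}\label{V}
V_h=\prod_{z^n=2/(\epsilon_nh)}X_{z,-\bar z},\qquad V_0=\mathrm{id},
\end{equation}
and we put $s_n=(n-2)/2$.

\begin{theorem}\label{B}
Let $n\ge2$ and $s\ge s_n$.

\textup{(a)} For every $Q\in M^s_\sigma$ and $t\in\mathbb R$ the limit
\[
\Phi_tQ=\lim_{N\to\infty}(V_{t/N})^NQ
\]
exists in $M^s_\sigma$, uniformly for bounded $t$ and for $Q$ in compact sets. The maps $\Phi_t$ form a jointly continuous group on $M^s_\sigma$ with precompact orbits, and $\|\Phi_tQ\|_s\le C(s,\|Q\|)\|Q\|_s$ for all $t$.

\textup{(b)} For smooth $Q$, $\Phi_tQ$ is the unique smooth solution of \eqref{eq} with initial value $Q$. Thus \eqref{eq} is globally well-posed in $M_\sigma^s$, in the sense that its solution map extends continuously from smooth data.

\textup{(c)} If $r\ge0$ and $Q\in M_\sigma^{r+3n}$, then for small $h>0$ and all $t\in h\mathbb Z$,
\[
\|(V_h)^{t/h}Q-\Phi_tQ\|_r\le C|t|h^2,
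\]
with $C$ independent of $t$ and $h$.
\end{theorem}

\begin{theorem}\label{C}
Let $n\ge3$ and $t\neq0$. There are smooth potentials $Q_N,Q\in M^0_\sigma$ such that $Q_N\to Q$ in $M^s$ for every $s<s_n$, while $\Phi_tQ_N$ does not converge to $\Phi_tQ$ even in the sense of distributions.
\end{theorem}

For $n=2$, discontinuity below $s_2=0$ is due to Molinet \cite{Mo}. The three theorems are derived in Sections 3, 4 and 5, after the preparations of Section 2. They are compared with earlier work in Section 6.

\section{Hamiltonian analysis of the generating fields}

Iterating \eqref{ric} expresses $a$ and $b$ as sums of \emph{trees}. A tree of degree $1$ is $(z\mp\partial)^{-1}f$ with $f\in\{u,v\}$. From trees $T_1,T_2$ of degrees $d_1,d_2$ one forms the tree $(z\mp\partial)^{-1}(T_1fT_2)$ of degree $d_1+d_2+1$. A \emph{monomial} is a product of trees. The degree $d$ part $P_{(d)}$ of $P$ is a signed sum of at most $C^d$ monomials, placed in the appropriate blocks. Each has the form
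\[
\hat T(k)=\sum_{k_1+\dots+k_d=k}m\,\hat f_1(k_1)\cdots\hat f_d(k_d),\qquad
m=\prod_{e=1}^d(z+i\xi_e)^{-1},
\]
where each $\pm\xi_e$ is a sum of some of the $k_j$. Since $|\operatorname{Re}z|\ge\delta\kappa$, we have $|m|\le C^dm^\#$, where $m^\#=\prod_e(\kappa+|\xi_e|)^{-1}$.

Let $T^\#$ be the same sum with $m$ replaced by $m^\#$ and the $\hat f_j$ by nonnegative sequences $g_j$. With $\Gamma=\prod_j\|g_j\|_{\ell^2}$, we claim that
\begin{gather}
\|T^\#\|_{\ell^1}\le C^d\kappa^{-d/2}\Gamma,\qquad
\|(\kappa+|k|)T^\#\|_{\ell^2}\le C^d\kappa^{(1-d)/2}\Gamma,\label{maj}\\
\|T^\#\|_{\ell^\infty}\le C^d\kappa^{-1-d/2}\Gamma\qquad(d\ge2).\label{majinf}
\end{gather}
For trees, \eqref{maj} follows by induction from $\ell^1*\ell^2*\ell^1\subset\ell^2$ and $\|(\kappa+|k|)^{-1}\|_{\ell^2}\le C\kappa^{-1/2}$. For products it follows from Young's inequality and the subadditivity of $\kappa+|k|$. To get \eqref{majinf} for a product, estimate two trees in $\ell^2$ and the rest in $\ell^1$. For a single tree use the bound $\kappa^{-1}\|T_1^\#\|_{\ell^1}\|g\|_{\ell^2}\|T_2^\#\|_{\ell^2}$.

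\begin{lemma}\label{series}
For large $z$, the equations \eqref{ric} have unique solutions with $|a|_W,|b|_W\le1$. They are analytic in $(z,Q)$ and satisfy $|a|_W+|b|_W\le C\kappa^{-1/2}$. For $s\ge0$,
\begin{equation}\label{tame}
\|(\kappa+|\partial|)P_{(d)}\|_s\le C^dd^{s+1}\kappa^{(1-d)/2}\|Q\|^{d-1}\|Q\|_s,
\end{equation}
and likewise for $a$ and $b$. Moreover, $P(z)$ is the only idempotent $P'\in H^1$ with $P'_x=[\ell(z),P']$ and $|P'-E|_W\le1/4$.
\end{lemma}

\begin{proof}
Since $|(z\mp\partial)^{-1}f|_W\le C\kappa^{-1/2}\|f\|$, both equations are contractions on the unit ball of the norm $|\cdot|_W$. By \eqref{maj} the tree series converge to their solutions. The inequality $\jb k^s\le d^s\sum_j\jb{k_j}^s$ gives \eqref{tame}.

The equations \eqref{ric} say precisely that the column spaces of $\binom1b$ and $\binom{-a}1$ are transported by \eqref{spec}. This proves the differential equation in \eqref{proj}. Conversely, the range and kernel of $P'$ are so transported. They are the graphs of $P'^{21}(P'^{11})^{-1}$ and $-(P'^{11})^{-1}P'^{12}$, which lie in the unit ball. Hence $P'=P$.
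\end{proof}

Next we quantify the expansion of $P$. Write $m\sim\sum_{j\ge d}m_jz^{-j}$, and put $r_J=m-\sum_{j\le J}m_jz^{-j}$ and $\Lambda=\max_j\jb{k_j}$. For fixed $d$ and $J$ we have $|m_j|\le C\Lambda^{j-d}$ and
\begin{equation}\label{rem}
|r_J|\le C\kappa^{-d}(\Lambda/\kappa)^{J+1-d}\qquad\text{if } d\le J+1\text{ or }\Lambda\le\kappa .
\end{equation}
This follows by expanding in geometric series when $\Lambda\le\kappa/2d$. Otherwise it follows from the triangle inequality and $|m|\le C\kappa^{-d}$.

\begin{lemma}\label{expand}
\textup{(a)} Let $r\ge0$ and $J\ge1$. On bounded subsets of $M^{r+J}$,
\[
\Big\|P(z)-\sum_{j\le J}P_jz^{-j}\Big\|_r\le C\kappa^{-J-1},
\]
and $b$ has an expansion of the same kind.

\textup{(b)} Let $n\ge2$. The maps $P_j:M^{s_n}\to H^{-n/2}$, $j\le n$, are continuous. Uniformly on compact subsets of $M^{s_n}$,
\[
\kappa^n\Big\|P(z)-\sum_{j\le n}P_jz^{-j}\Big\|_{-n/2}\to0\qquad(\kappa\to\infty).
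\]
\end{lemma}

\begin{proof}
(a) By \eqref{tame}, the degrees $d>2J$ contribute $O(\kappa^{-J-1})$. For $d\le2J$ we have $|r_J|\le C\kappa^{-J-1}\Lambda^J$. Estimate the factor of highest frequency in $\ell^2$ and the others in $\ell^1$, which is possible because $r+J\ge1$.

(b) By \eqref{tame}, the degrees $d\ge2n$ contribute $O(\kappa^{-n-1/2})$ to $P$ in $L^2$. Finitely many monomials remain. For each of them, $\kappa^nr_n\to0$ at fixed frequencies. It therefore suffices to show that the multiplier $\kappa^nr_n$ defines a multilinear map $(H^{s_n})^d\to H^{-n/2}$ that is bounded uniformly in $z$. For $d=1$ this holds because $\kappa^n|r_n|\le C|k|^{n-1}$.

Let $d\ge2$. For $\Lambda\le\kappa$ use \eqref{rem}. For $\Lambda>\kappa$ estimate the terms of $r_n$ separately, with $|m|\le C(\Lambda/\kappa)^{n-2}m^\#$. In both cases
\begin{equation}\label{key}
\kappa^n|r_n|\le C\Lambda^{n-2}\big(\Lambda^{2-d}+\kappa^2m^\#\big).
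\end{equation}
Pair the monomial with $\phi\in H^{n/2}$ of frequency $k_0$. Since $k_0+\dots+k_d=0$, the two largest of the $\jb{k_j}$ are comparable. Hence $\Lambda^{n-2}\le C\prod_{j=0}^d\jb{k_j}^{s_n}$.

Put $g_0=\jb k^{s_n}|\hat\phi|$ and $g_j=\jb k^{s_n}|\hat f_j|$. Then $\|g_0\|_{\ell^1}\le C\|\phi\|_{n/2}$. As $\Lambda^{2-d}\le\prod_{j\ge3}\jb{k_j}^{-1}$, the first term of \eqref{key} contributes at most
\[
C\|g_0\|_{\ell^1}\|g_1\|_{\ell^2}\|g_2\|_{\ell^2}\prod_{j\ge3}\|\jb k^{-1}g_j\|_{\ell^1}\le C\|\phi\|_{n/2}\Gamma.
\]
By \eqref{majinf}, the second contributes at most $C\kappa^{1-d/2}\|g_0\|_{\ell^1}\Gamma$. This proves the uniform bound. The estimate of the first term also covers the multipliers $m_j$, $j\le n$, and gives the continuity of $P_j$.
\end{proof}

The conservation laws are generated by $A(z)=\int\tr\,ub(z)$. The following identities are classical for smooth potentials \cite{FT}. We check them on $M^0$, writing $d$ for the differential in $Q$.

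\begin{lemma}\label{ham}
For large $z\neq\mu$,
\begin{equation}\label{lax}
dA(\mu)\,\dot Q=\int\tr P(\mu)\dot Q,\qquad dP(\mu)\,Y_z=\frac{[P(z),P(\mu)]}{z-\mu}.
\end{equation}
The fields $Y_z$ and $K_0$ all commute, and they preserve $A(\mu)$ and $\int\tr uv$.
\end{lemma}

\begin{proof}
At the parameter $\mu$, the equations \eqref{ric} read
\begin{equation}\label{frame}
\Psi_x=\ell\Psi-\Psi\Delta,\qquad
\Psi=\begin{pmatrix}1&-a\\b&1\end{pmatrix},\qquad \Delta=\diag(\mu+ub,-va),
\end{equation}
and $P=\Psi E\Psi^{-1}$. A variation of $Q$ gives $\dot\Delta=\Psi^{-1}\dot Q\Psi+[\Delta,\Xi]-\Xi_x$ with $\Xi=\Psi^{-1}\dot\Psi$. Applying $\int\tr(E\,\cdot)$ yields the first identity.

By \eqref{proj}, $B=P(z)/(z-\mu)$ satisfies $B_x+[B,\ell(\mu)]=Y_z$. Hence $U=dP(\mu)Y_z-[B,P(\mu)]$ satisfies $U_x=[\ell(\mu),U]$ and $U=P(\mu)U+UP(\mu)$. So $\Psi^{-1}U\Psi$ is block off-diagonal, and its upper block $g$ solves $(\mu-\partial)g=-ubg-gva$. This gives $|g|_W\le C|\mu|^{-1/2}|g|_W$, that is, $g=0$. The lower block vanishes in the same way, which proves the second identity.

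Now $dY_\mu\,Y_z=[E,[P(z),P(\mu)]]/(z-\mu)$ is symmetric in $z$ and $\mu$, so these fields commute. Integration by parts gives
\[
dA(\mu)Y_z=\int\tr B\big([\ell(\mu),P(\mu)]-P(\mu)_x\big)=0.
\]
The field $K_0$ generates conjugation by $e^{\tau E}$, under which $P$ is covariant and $A$ is invariant. Finally, the derivative of $\int\tr uv$ along $Y_z$ is $\int\tr Q[E,P(z)]=-dA(z)K_0=0$.
\end{proof}

\section{Exact vertex operator analysis}

We begin with the operators $X_z^\pm$.

\begin{proof}[Proof of Theorem \ref{A}\textup{(a)}]
Write $Q^+=X^+_zQ=(u^+,v^+)$, and put $b'=v/z$ and $c=-z\partial_za$. By Lemma \ref{series}, $Q^+$ is bounded in $M^0$ and tends to $Q$ as $z\to\infty$. Cauchy's estimate in a slightly larger sector gives $|c|_W\le C\kappa^{-1/2}$, and clearly $|b'|_W\le C\kappa^{-1}$.

The definition of $v^+$ and the $z$-derivative of the equation for $a$ give
\[
(z+\partial)b'=v^+-b'u^+b',\qquad c_x=(z+u^+b')c-(1-cb')u^+ .
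\]
Let $\psi=\binom1{b'}$, $\varphi=(1-cb'\ \ c)$, $\ell^+=zE+Q^+$ and $\Delta'=z+u^+b'$. The first equation says that $\psi_x=\ell^+\psi-\psi\Delta'$. The second is the last block of $\varphi_x=-\varphi\ell^++\Delta'\varphi$, and the other block follows from $\varphi\psi=1$. By Lemma \ref{series}, $P(z;Q^+)=\psi\varphi$. Consequently
\[
Z_z(Q^+)=\big(c-u^+/z,\ v^+/z-b'+b'cb'\big).
\]
Differentiating the definition of $Q^+$ in $z$ gives the negative of this expression. The statement for $X^-_z$ follows by exchanging $u$ with $v$, $a$ with $b$, and $x$ with $-x$.
\end{proof}

The linear part of $D_z$ multiplies $\hat u_k$ by $-\log(1-ik/z)$ and $\hat v_k$ by $\log(1+ik/z)$. These multipliers are unbounded. Their differences at $z$ and $w$, however, are bounded by a constant depending only on $\delta$ when $\delta\le|z/w|\le\delta^{-1}$. The nonlinear part of $Y_z$ starts in degree $3$. By \eqref{tame}, the nonlinear part of $D_z$ therefore has $M^s$ norm at most $C\kappa^{-1}\|Q\|^2\|Q\|_s$. It follows that $D_{z,w}$ is analytic in each $M^s$, $s\ge0$, with
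\begin{equation}\label{Dbound}
\|D_{z,w}(Q)\|_s\le C\|Q\|_s .
\end{equation}
For $s=0$ and $z,w$ large, this constant and the Lipschitz constant depend only on $\delta$. By Gronwall's inequality, $\exp(\tau D_{z,w})Q$ exists for $|\tau|\le1$.

By dominated convergence, $D_{rz,rw}(Q)\to0$ and $dD_{rz,rw}(Q)\dot Q\to0$ as $r\to\infty$. So $D_{z,w}$ and its differential are pointwise limits of integrals of the fields $Z_\mu$ over finite segments and of their differentials. By Lemma \ref{ham}, the fields $D_{z,w}$ commute with one another and with every $Z_\mu$. They also preserve $A(\mu)$ and $\int\tr uv$.

\begin{proof}[Proof of Theorem \ref{A}\textup{(b)}]
Form $\Psi$ as in \eqref{frame}, but from $a=a(z)$ and $b=b(w)$. Put
\[
\Pi=\Psi E\Psi^{-1},\qquad \Sigma=z+(w-z)\Pi,\qquad Q'=Q+[E,\Sigma].
\]
Then $X_{z,w}Q$ is the conjugate of $Q'$ by $\diag(z/w,1)$, and $\|Q'\|\le C\|Q\|$. The Riccati equations give $\Psi_x=(E\Sigma+Q)\Psi-\Psi\Delta$ with $\Delta$ block diagonal. Therefore
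\begin{equation}\label{dar}
\Sigma_x=[E\Sigma+Q,\Sigma]=Q'\Sigma-\Sigma Q.
\end{equation}

Let $S=\partial_z\Sigma=1-\Pi+(w-z)\partial_z\Pi$. The range of $\Pi$ does not depend on $z$, so $(\partial_z\Pi)\Pi=0$ and $\partial_z\Pi=\Pi\,\partial_z\Pi$. It follows that $S\Pi=0$, $S\Sigma=zS$ and $S^2=S$. Differentiate \eqref{dar} in $z$ and use $SE\Sigma=zSE+S(Q'-Q)$. The result is
\[
S_x=[E,S]\Sigma+Q'S-SQ=[zE+Q',S].
\]
Cauchy's estimate gives $|1-S-E|_W\le C\kappa^{-1/2}$. Hence $1-S=P(z;Q')$ by Lemma \ref{series}, and $\partial_zQ'=[E,S]=-Y_z(Q')$.

Similarly, the kernel of $\Pi$ does not depend on $w$. So $S'=\partial_w\Sigma$ satisfies $S'\Sigma=wS'$ and $S'^2=S'$. The same computation gives $S'=P(w;Q')$ and $\partial_wQ'=Y_w(Q')$. Taking the conjugation into account,
\begin{equation}\label{ode}
\partial_zX_{z,w}Q=-Z_z(X_{z,w}Q),\qquad \partial_wX_{z,w}Q=Z_w(X_{z,w}Q).
\end{equation}

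For $r\ge1$ put $\mathcal D_r=D_{rz,rw}$ and $\mathcal Z_r=\partial_r\mathcal D_r=wZ_{rw}-zZ_{rz}$. These two fields commute, so variation of constants gives
\[
\partial_r\exp(-\mathcal D_r)=-d\exp(-\mathcal D_r)\,\mathcal Z_r.
\]
Together with \eqref{ode}, this shows that $\exp(-\mathcal D_r)X_{rz,rw}Q$ does not depend on $r$.

Let $r\to\infty$. Then $rz\,a(rz)\to u$ and $rw\,b(rw)\to v$ in $L^2$, so $X_{rz,rw}Q\to Q$. The fields $\mathcal D_r$ are uniformly Lipschitz and $\mathcal D_r(Q)\to0$. The constant value is therefore $Q$, and $r=1$ gives the claim.
\end{proof}

\begin{remark}
The first component of \eqref{two} tends to $za(z)$ as $w\to\infty$, and the second tends to $wb(w)$ as $z\to\infty$. These are the functions $\tilde u$ and $\tilde v$ of \cite{BP}.
\end{remark}

\section{The product representation}

Let $Q\in M^0_\sigma$. Taking adjoints in \eqref{ric} gives $b(-\bar z)=-\sigma a(z)^*$, and hence $Z_z^{21}=\sigma(Z^{12}_{-\bar z})^*$. It follows that $D_{z,-\bar z}$ and $\epsilon_nK_n$ are tangent to the real subspace.

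Fix $\rho$, and call a vector field \emph{admissible} if it is a real linear combination of fields $D_{z,-\bar z}$ with $z$ large. Admissible fields commute. They preserve $A(\mu)$ and $\|Q\|^2=2\sigma\int\tr uv$. By \eqref{Dbound} they are complete on $\{Q\in M^s_\sigma:\|Q\|\le\rho\}$ for every $s\ge0$. For a subset $\mathcal S$ of this ball, let $\mathcal O(\mathcal S)$ be the union of its images under all admissible flows.

\begin{lemma}\label{compact}
Let $s\ge0$. If $Q'\in\mathcal O(\{Q\})$, then $\|Q'\|_s\le C(s,\rho)\|Q\|_s$. If $\mathcal S$ is precompact in $M^s_\sigma$, then so is $\mathcal O(\mathcal S)$.
\end{lemma}

\begin{proof}
Fix an integer $l\ge3s+1$, and let $\Av$ denote the average over the roots of $z^{2l}=(-1)^{l+1}\kappa^{2l}$. These roots make angles of at least $\pi/2l$ with the imaginary axis. For $\kappa\ge\kappa_1(s,\rho)$ we claim that the conserved quantity $\|u\|^2-\sigma\Av(zA(z))$ equals
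\begin{equation}\label{tail}
\mathcal T_\kappa(u)+O\big(\kappa^{-1-2s}\|Q\|_s^2\big),\qquad
\mathcal T_\kappa(u)=\sum_k\frac{k^{2l}}{\kappa^{2l}+k^{2l}}|\hat u_k|^2 .
\end{equation}
The quadratic part of $\sigma zA(z)$ is $\sum_k z(z-ik)^{-1}|\hat u_k|^2$, which accounts for $\mathcal T_\kappa$. By \eqref{maj}, a tree $T$ of degree $d$ in $b$ contributes at most $C^d\kappa^{(1-d)/2}\|Q\|^{d+1}$ to $zA$. The sum over $d\ge4s+3$ is thus within the stated error.

Let $3\le d<4s+3$. The average annihilates $z^{-j}$ for $0<j<2l$, so $\Av(zm)=\Av(zr_{2l})$. Since $2l+1-d\ge2s$, \eqref{rem} gives
\[
|\Av(zm)|\le C\kappa(\Lambda/\kappa)^{2s}m^\#
\]
for $\Lambda\le\kappa$. For $\Lambda>\kappa$ this bound is immediate. The frequencies in $\int\tr uT$ sum to zero, so $\Lambda^{2s}$ can be shared between the two factors of highest frequency. Then \eqref{maj} bounds the contribution by $C\kappa^{1-2s-(d+1)/2}\|Q\|_s^2$. This proves \eqref{tail}.

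For $R\ge\kappa_1$, put $I_R=\int_R^\infty \mathcal T_\kappa\,\kappa^{2s-1}d\kappa$ if $s>0$, and $I_R=\mathcal T_R$ if $s=0$. Then $I_R(u)=\sum_k w_R(k)|\hat u_k|^2$. The weights satisfy $w_R(k)\le C\jb k^{2s}$ for all $k$, and $w_R(k)\ge c\jb k^{2s}$ for $|k|\ge R$, with constants independent of $R$. For fixed $k$, $w_R(k)\to0$ as $R\to\infty$. Applying \eqref{tail} to $Q$ and $Q'$, we obtain
\[
\sum_{|k|\ge R}\jb k^{2s}|\hat u'_k|^2\le CI_R(u)+CR^{-1}\big(\|u\|_s^2+\|u'\|_s^2\big).
\]
Add the low frequencies, which are controlled by $\|u'\|=\|u\|$. For one sufficiently large $R$ the last term can be absorbed, and the first assertion follows. Since $I_R\to0$ uniformly on precompact sets, the tails of the elements of $\mathcal O(\mathcal S)$ are uniformly small. This gives the second assertion.
\end{proof}

We turn to the product \eqref{V}. Put $\zeta=2/(\epsilon_nh)$. The roots of $z^n=\zeta$ make angles of at least $\pi/2n$ with the imaginary axis, so they are large when $h$ is small. The map $z\mapsto-\bar z$ takes them onto the roots of $z^n=-\zeta$. By Theorem \ref{A}(b),
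\[
V_h=\exp G_h,\qquad G_h=\sum_{z^n=\zeta}D_{z,-\bar z}=-G_{-h},
\]
and $G_h$ is admissible. For $h>0$ set $\Phi^h_t=\exp(tG_h/h)$. Then $(V_{t/N})^N=\Phi_t^{|t|/N}$ for $t\ne0$.

Define the linear functional
\[
L_hf=\frac1{nh}\Big(\sum_{z^n=\zeta}f(z)-\sum_{z^n=-\zeta}f(z)\Big).
\]
With $\kappa^n=2/h$, it satisfies
\begin{equation}\label{L}
|L_hf|\le\kappa^n\max|f(z)|,\qquad L_hz^{-n}=\epsilon_n,\qquad L_hz^{-j}=0\quad(0\le j<3n,\ j\ne n).
\end{equation}
The substitution $\eta=hr^{-n}$ in \eqref{gen} gives
\begin{equation}\label{G}
\frac{G_h}h=\frac1h\int_0^hL_\eta(zY_z)\,d\eta ,
\end{equation}
where the improper integral converges in $M^s$.

\begin{proof}[Proof of Theorem \ref{B}\textup{(a)}]
Let $\mathcal S\subset M^s_\sigma$ be compact. By Lemma \ref{compact}, the closure $\mathcal C$ of $\mathcal O(\mathcal S)$ is compact. Fix a large $\mu$ and consider the continuous map
\[
F:\mathcal C\to H^{-n/2},\qquad F(Q)=P(\mu;Q).
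\]
It is injective. Indeed, $P(\mu)$ determines $a$ and $b$. If $Q$ and $Q'$ have the same $a$ and $b$, then $u-u'=a(v-v')a$ and $v-v'=b(u-u')b$, which forces $Q=Q'$ because $a$ and $b$ are small. Hence $F^{-1}:F(\mathcal C)\to M^s$ is uniformly continuous.

By \eqref{lax},
\[
dF\,L_\eta(zY_z)=[B_\eta,F],\qquad B_\eta=L_\eta\Big(\frac{z}{z-\mu}P(z)\Big).
\]
Lemma \ref{expand}(b) and \eqref{L} show that
\[
B_\eta\to B_0:=\epsilon_n\sum_{j=0}^n\mu^{n-j}P_j\quad\text{in }H^{-n/2}\text{ as }\eta\to0,
\]
uniformly on $\mathcal C$. By \eqref{tame}, $F$ is bounded in $H^{s_n+1}=H^{n/2}$. This space is an algebra, so by duality it acts boundedly on $H^{-n/2}$. From \eqref{G} we conclude that
\[
\omega(h):=\sup_{\mathcal C}\big\|dF\,(G_h/h)-[B_0,F]\big\|_{-n/2}\to0\qquad(h\to0).
\]

Since admissible fields commute,
\begin{equation}\label{diff}
\Phi_t^h=\exp\big(t(G_h/h-G_{h'}/h')\big)\circ\Phi_t^{h'}.
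\end{equation}
For $Q\in\mathcal S$, the trajectory of the difference field starting at $\Phi^{h'}_tQ$ stays in $\mathcal C$. Therefore
\[
\|F(\Phi_t^hQ)-F(\Phi^{h'}_tQ)\|_{-n/2}\le|t|\big(\omega(h)+\omega(h')\big).
\]
Thus $\Phi^h_tQ$ converges in $M^s$ as $h\to0$, uniformly for $Q\in\mathcal S$ and bounded $t$.

The limit is jointly continuous, because a convergent sequence together with its limit is compact. The group law passes to the limit by uniform convergence on $\mathcal C$. The norm bound and the precompactness of orbits follow from Lemma \ref{compact}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}\textup{(b)} and \textup{(c)}]
Lemma \ref{expand}(a) with $J=3n$ gives
\[
zY_z=\sum_{j<3n}K_jz^{-j}+O(\kappa^{-3n})
\]
in $M^r$, on bounded subsets of $M^{r+3n}$. On such sets, \eqref{L} and \eqref{G} yield
\begin{equation}\label{cons}
\|G_h/h-\epsilon_nK_n\|_r\le Ch^2 .
\end{equation}
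By Lemma \ref{compact}, $\mathcal O(\{Q\})$ is such a set. Hence \eqref{diff} gives $\|\Phi^h_tQ-\Phi_t^{h'}Q\|_r\le C|t|(h^2+h'^2)$ for all $t$. Letting $h'\to0$ proves (c).

For smooth $Q$, the estimate \eqref{cons} allows us to pass to the limit in the integral equation for $\Phi_t^hQ$. So $\Phi_tQ$ is a smooth solution of \eqref{eq}.

Let $Q(t)$ be any smooth solution on a compact interval containing $0$. The map $\Phi^h_{-t}$ preserves the field $G_{h'}/h'$. Letting $h'\to0$, we see that it preserves $\epsilon_nK_n$ at smooth potentials. Therefore
\[
\frac d{dt}\Phi^h_{-t}Q(t)=\Big(\epsilon_nK_n-\frac{G_h}h\Big)\big(\Phi_{-t}^hQ(t)\big)=O(h^2)\quad\text{in }M^0.
\]
Integrating and letting $h\to0$ gives $\Phi_{-t}Q(t)=Q(0)$, which proves uniqueness.
\end{proof}

\begin{remark}
For $n\ge4$, every $\Phi_tQ$ with $Q\in M_\sigma^{s_n}$ solves \eqref{eq} in the sense of distributions. The nonlinear terms of $K_n$ carry at most $2s_n$ derivatives. After pairing with a test function, these can be shared between the two highest frequencies. The other factors lie in $\ell^1$ because $s_n\ge1$. So $K_n$ is continuous from $M^{s_n}$ to distributions.
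\end{remark}

\section{The regularity threshold}

The obstruction below $s_n$ is a phase rotation that a high frequency wave induces on the mean value.

\begin{proof}[Proof of Theorem \ref{C}]
Potentials in which only the upper left entry of $u$ is nonzero evolve by the scalar hierarchy. We may therefore take $p=q=1$. Fix a constant $c\ne0$ and $\gamma>0$, and let $u_N(\tau)$ be the solution with
\[
u_N(0)=c+\gamma N^{-s_n}e^{iNx}.
\]
These data tend to $c$ in $H^s$ for every $s<s_n$.

By uniqueness, $u_N$ has period $2\pi/N$. Write $u_N=c_N+y$, where $c_N(\tau)$ is the mean. The frequencies of $y$ lie in $N\mathbb Z\setminus\{0\}$. Theorem \ref{B}(a) gives $\|y\|_s\le C_sN^{s-s_n}$ for $s\ge s_n$, uniformly in time. By the Cauchy--Schwarz inequality,
\[
\sup_x|\partial^jy|\le C_jN^{j-s_n}\qquad(j\ge0).
\]
In particular, conservation of $\|u_N\|$ gives $|c_N|^2=|c|^2+O(N^{-1})$.

Consider the mean of a differential monomial in $u_N,\bar u_N$ with $j\le n-2$ derivatives. On expanding it, the terms linear in $y,\bar y$ have mean zero. A term with $e\ge2$ such factors is $O(N^{j-es_n})$. This is $O(N^{-1/2})$ unless $e=2$ and $j=n-2$. The surviving terms involve
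\[
\beta=\sum_kk^{n-2}|\hat y_k|^2,\qquad \beta'=\sum_kk^{n-2}\hat y_k\hat y_{-k}.
\]
Note that $\beta'=0$ for odd $n$, and $|\beta'|\le\beta$ for even $n$.

By Lemma \ref{expand}(a), the coefficient of $z^{1-n}$ in $A(z)$ is conserved. It equals $\int u(-\partial)^{n-2}v$ plus terms with at most $n-4$ derivatives. Its value at $u_N$ is thus a polynomial in $|c_N|^2$, plus $\sigma i^{n-2}\beta+O(N^{-1/2})$. Since $\beta=\gamma^2$ initially, $\beta=\gamma^2+O(N^{-1/2})$ at all times.

Next, \eqref{proj} gives $P_{n+1}^{12}=\partial P_n^{12}+2uP_n^{11}$, so that $\dot c_N=2\epsilon_n\int uP_n^{11}$. The quadratic part of $P_n^{11}$ comes from $-ab$ and equals
\[
-\sum_{j+j'=n-2}\partial^ju\,(-\partial)^{j'}v .
\]
The other terms of $P_n^{11}$ have fewer derivatives. We count the surviving contributions to $\int uP_n^{11}$ according to which factor is replaced by its mean:
\begin{itemize}
\item the outer $u$ gives $-\sigma i^{n-2}(n-1)\beta c_N$;
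\item the inner $u$ gives $-\sigma i^{n-2}\beta c_N$;
\item the factor $v$ gives $-\sigma i^{n-2}\beta'\bar c_N$.
\end{itemize}
Constant solutions keep their modulus, so they satisfy $\dot c=i\vartheta(|c|^2)c$ with a real polynomial $\vartheta$. Altogether,
\[
\dot c_N=i\vartheta(|c_N|^2)c_N\pm2i\big(n\beta c_N+\beta'\bar c_N\big)+O(N^{-1/2}),
\]
with a sign depending only on $n$ and $\sigma$.

Let $\theta_N(\tau)$ be the continuous argument of $c_N(\tau)/\Phi_\tau c$ with $\theta_N(0)=0$. Then
\[
2(n-1)\gamma^2-o(1)\le\pm\dot\theta_N\le2(n+1)\gamma^2+o(1)
\]
uniformly in time. Choose $\gamma^2=1/((n+1)|t|)$. Since $n\ge3$, we get $1-o(1)\le|\theta_N(t)|\le2+o(1)$. Hence the mean of $u_N(t)$ does not converge to $\Phi_tc$.
\end{proof}

\section{Concluding remarks}

The algebraic ingredients used above are classical. The formal vertex representation appears in \cite{PV,BP}, and for matrices in \cite{DMH}. Elementary B\"acklund transformations and their reading as discrete flows go back to \cite{Ko,DJM}; see \cite{Ts} for the history and the matrix case. Formula \eqref{two} is a normalized Darboux transformation \cite{TU}. In finite dimensions, interpolating such maps by Hamiltonian flows is a standard device \cite{Su}. Products of Miwa shifts over roots of unity were used by Vekslerchik \cite{Ve} to discretize the higher Ablowitz--Ladik flows. What Theorem \ref{A} adds is an exact identity on the periodic $L^2$ phase space between the Darboux map and the exponential of a convergent $D_z-D_w$. This identity makes the convergence proof possible.

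That proof adapts the method of commuting flows of Killip and Vi\c{s}an \cite{KV}, applied to NLS on the line in \cite{HKV}. Lemma \ref{compact} follows the approach to conservation laws of \cite{KVZ,KT}. Klaus, Koch and Liu \cite{KKL} treated the whole KdV hierarchy by commuting flows, and asked in that setting whether vertex operators can be defined for rough data. On the circle they reach $H^{(n-3)/2}$ for the real-valued Gardner flow of odd order $n$. This is consistent with Theorem \ref{C}, since $\beta=0$ for real $u$ and odd $n$.

For scalar periodic potentials, the first three exponents in Theorem \ref{B} were known:
\begin{itemize}
\item $s_2=0$, by Bourgain \cite{Bo}, with sharpness by Molinet \cite{Mo};
\item $s_3=1/2$, by \cite{Bo,KVZ}, with nonexistence below it by Chapouto \cite{Ch};
\item $s_4=1$, by Kato \cite{Ka}, who also proves unconditional uniqueness.
\end{itemize}
Birkhoff coordinates give another approach in the scalar defocusing case \cite{GK,KM}. Adams \cite{Ad} proved well-posedness for all even flows on the line, and showed that on the circle the fourth-order flow map is not $C^3$. Kotani, Wang, Xu and Zhang \cite{KWXZ} recently constructed all scalar flows, for both signs, by a Sato-type method that uses rational approximation of the multiplier. Their class of data includes $W^{2n+1,\infty}(\mathbb R)$ and is not restricted to periodic functions. For periodic data, Theorem \ref{B} lowers this requirement from $2n+1$ bounded derivatives to $(n-2)/2$ derivatives in $L^2$.

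To our knowledge, the sharp threshold is new for $n\ge5$, as is its extension to matrix potentials for the whole hierarchy. We also know of no earlier proof, for any $n$, that the products \eqref{V} converge at this regularity.

At the zero potential, $V_h$ linearizes to the Crank--Nicolson multiplier
\[
\frac{1+\frac h2\epsilon_n(ik)^n}{1-\frac h2\epsilon_n(ik)^n}.
\]
It may thus be viewed as a nonlinear Crank--Nicolson scheme that preserves every $A(\mu)$. Two questions are left open. We have not proved uniqueness among all distributional solutions in $C(\mathbb R;M_\sigma^{s_n})$. It would also be of interest to know how far below $s_n$ the products converge once the phase rotation of Section 5 is removed.

\end{document}
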